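\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ntr}{\overline{tr}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\arsinh}{arsinh}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\lmax}{\lambda_{\max}}
\newcommand{\lprod}{\lambda_{\mathrm{prod}}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\QMA}{\mathsf{QMA}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

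\title[Product states and traceless local Hamiltonians]{The optimal product-state approximation of traceless local Hamiltonians and the QMA-hardness of beating it}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how well product states approximate the largest eigenvalue of a traceless $k$-local Hamiltonian on $n$ qubits. For $k=2$, a theorem of Lieb, as extended by Bravyi, Gosset, K\"onig and Temme, guarantees a constant factor. For larger $k$, constant factors were known for the operator norm and for Hamiltonians whose terms all have the same weight. We show that Lieb's theorem fails for every $k\ge3$. The worst-case ratio is $\Theta(n^{\alpha_k})$, where $\alpha_3=1/2$, $\alpha_k=k/2-1$ for even $k$, and $\alpha_k=k/2-3/4$ for odd $k\ge5$. The same exponent is a complexity threshold: approximating the largest eigenvalue within a sufficiently large multiple of $n^{\alpha_k}$ is in NP, while approximating it within $n^{\alpha_k-\varepsilon}$ is QMA-complete. Hence no family of states with classically computable energies improves on the exponent of product states, unless NP equals QMA. The upper bounds for odd $k$ come from a rounding which colors the qubits with random signs and predicts each color class from the other.
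\end{abstract}

\maketitle

\section{Introduction}
Estimating the extremal energy of a local Hamiltonian $H$ on $n$ qubits is a central task in many-body physics and in quantum complexity theory. To inverse polynomial accuracy it is $\QMA$-complete~\cite{KKR}. One therefore often optimizes only over product states, as in mean-field theory, and replaces the largest eigenvalue $\lmax(H)$ by
\[
\lprod(H)=\max_{\phi=\phi_1\otimes\dots\otimes\phi_n}\langle\phi|H|\phi\rangle ,
\]
where the $\phi_i\in\mathbb C^2$ are unit vectors. (Ground energies are obtained by passing to $-H$.) If $H$ is traceless, both quantities measure the gain over the maximally mixed state. The worst-case quality of the approximation is then
\begin{equation}\label{eq:ratio}
R_k(n)=\sup\Bigl\{\frac{\lmax(H)}{\lprod(H)}\;:\;H\ne0\text{ traceless and $k$-local on $n$ qubits}\Bigr\},
\end{equation}
where $k$-local means that each term acts on \emph{at most} $k$ qubits.

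Dimension-free bounds are known in three situations. First, $R_2(n)\le9$. This is due to Lieb~\cite{Lieb} when there are no one-body terms, and to Bravyi, Gosset, K\"onig and Temme~\cite{BGKT} in general. Second, if every Pauli term has weight exactly $k$, then $\lmax(H)\le3^k\lprod(H)$; see~\cite[Appendix~E]{ACKK} and the discussion in~\cite{BSVZ}. Third, Becker, Slote, Volberg and Zhang~\cite{BSVZ} proved for all $k$-local $H$ that product states approximate the operator norm $\|H\|$ within a factor depending only on $k$. The tightness of such constants is studied in~\cite{SVZ}. Product states also give guarantees of other types, for sums of positive semidefinite terms~\cite{GK}, with additive error~\cite{Bergamaschi,BH}, and in terms of the number of interactions per qubit~\cite{HM}.

None of these results determines~\eqref{eq:ratio} for $k\ge3$. In particular, a bound on the norm does not control a prescribed end of the spectrum, because $\lmax(H)$ can be much smaller than $\|H\|$. Hypercontractivity gives $R_k(n)=O(n^{k/2})$ (Remark~\ref{rem:easy}). To our knowledge this was the best available upper bound, and it was open whether $R_k(n)$ is bounded in $n$.

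In this work we prove that, for every fixed $k\ge2$,
\begin{equation}\label{eq:alpha}
R_k(n)=\Theta(n^{\alpha_k}),\qquad
\alpha_k=\begin{cases}k/2-1,&k\text{ even},\\ 1/2,&k=3,\\ k/2-3/4,&k\ge5\text{ odd}.\end{cases}
\end{equation}
For $k\ge3$ we also show that approximating $\lmax(H)$ within $n^{\alpha_k-\varepsilon}$ is $\QMA$-complete, while~\eqref{eq:alpha} places approximation within a large multiple of $n^{\alpha_k}$ in $\NP$. The hardness result does not assume the quantum PCP conjecture. It separates the ground energy from the operator norm, whose approximation within a large constant is in $\NP$ by~\cite{BSVZ}. As a by-product, we find how much white noise is needed to make the $k$-body marginals of every state consistent with a separable state.

\subsection{Outline}
Section~\ref{sec:review} recalls two basic tools, random Pauli measurements and random product states. Section~\ref{sec:upper} proves the upper bounds in~\eqref{eq:alpha}. It starts with a short argument for even $k$ and then develops the rounding needed for odd $k$. Section~\ref{sec:lower} constructs Hamiltonians attaining these bounds, which completes the proof of~\eqref{eq:alpha} in Theorem~\ref{thm:main}. The same construction gives the complexity results of Section~\ref{sec:complexity}. Section~\ref{sec:conclusions} discusses what remains open.

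\subsection{Notation}
The locality $k$ is fixed. The letter $C$ and all implied constants depend only on $k$, and $C$ may change from line to line. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, $\|X\|_{L^p}=(\E|X|^p)^{1/p}$, and $\ntr$ for the trace divided by the dimension. A Rademacher variable is a uniformly random sign.

A vector $x\in\R^{3n}$ consists of blocks $x_1,\dots,x_n\in\R^3$, and $\B=\{x:|x_i|\le1\text{ for all }i\}$ is the product of the Bloch balls. The letter $J$ denotes a subset of $\{1,\dots,n\}\times\{1,2,3\}$ whose elements have distinct first components. We put $x^J=\prod_{(i,\nu)\in J}x_{i,\nu}$ and $\sigma_J=\prod_{(i,\nu)\in J}\sigma_{i,\nu}$, where $\sigma_{i,\nu}$ is the $\nu$th Pauli matrix on qubit $i$. A traceless $k$-local Hamiltonian and its \emph{symbol} are
\[
H=\sum_{1\le|J|\le k}c_J\sigma_J,\qquad f(x)=\sum_{1\le|J|\le k}c_Jx^J,\qquad c_J\in\R .
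\]
The part of $f$ of degree $j$ is $f_j$, and $\|c\|_1,\|c\|_2$ are the norms of the coefficient vector. For $x\in\B$, the number $f(x)$ is the energy of the product state with Bloch vectors $x_i$. Since $f$ is affine in each block,
\[
V:=\lprod(H)=\max_{x\in\B}f(x).
\]

\section{Review of basic tools}\label{sec:review}
The material in this section is standard. We include the short proofs to fix the forms that we need.

\subsection{Random Pauli measurements}
Let $\rho$ be a state on $n$ qubits. Measure each qubit in an independent, uniformly random Pauli basis. If qubit $i$ is measured in basis $\nu$ with outcome $z\in\{\pm1\}$, put $y_i=3ze_\nu\in\R^3$. This measurement underlies the proof of Lieb's theorem in~\cite{BGKT}, and $y$ is the classical shadow of~\cite{HKP}.

\begin{lemma}\label{lem:shadow}
The random vector $y$ has the following properties.
\begin{enumerate}
\item $|y_i|=3$ for all $i$, and $\E f(y)=\tr(H\rho)$.
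\item For every fixed set $S$ of qubits and every $i\notin S$, we have $\bigl|\E[y_i\mid (y_j)_{j\in S}]\bigr|\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The single-qubit measurement operators are $M_{\nu,z}=(I+z\sigma_\nu)/6$. They sum to $I$ and satisfy $\sum_z3zM_{\nu,z}=\sigma_\nu$. Hence $\E\, y^J=\tr(\rho\sigma_J)$, which gives (1). Let $M\succeq0$ be the measurement operator of an outcome on $S$ of positive probability, and let $v\in\R^3$ be a unit vector. The conditional expectation of $\ip v{y_i}$ given this outcome is
\[
\frac{\tr\bigl(\rho M\sum_\nu v_\nu\sigma_{i,\nu}\bigr)}{\tr(\rho M)}.
\]
This is at most $1$, because $\sum_\nu v_\nu\sigma_{i,\nu}\preceq I$ and $M$ acts on other qubits.
\end{proof}

Thus $y$ has the right energy, but it lies outside $\B$. The point $y/3$ lies in $\B$, but it damps $f_j$ by $3^{-j}$. This damping is harmless only if a single degree is present.

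\subsection{Random product states}
We use hypercontractivity in the following form.

\begin{theorem}[Theorem 9.21 in~\cite{ODonnell}]\label{thm:hyper}
If $F$ is a real polynomial of degree at most $k$ in independent Rademacher variables and $p\ge2$, then $\|F\|_{L^p}\le(p-1)^{k/2}\|F\|_{L^2}$.
\end{theorem}

For $k=1$ this is Khintchine's inequality. The next consequence goes back to work on the advantage over a random assignment~\cite{HV}; see~\cite{HM} for its use with Hamiltonians.

\begin{lemma}\label{lem:coeff}
We have $\|c\|_2\le2\cdot3^{3k/2}\,V$. In particular, $V>0$ if $H\neq0$.
\end{lemma}

\begin{proof}
Let $\zeta\in\{\pm1\}^{3n}$ be uniform and put $F=f(\zeta/\sqrt3)$. Then $\E F=0$, $F\le V$ and $\|F\|_{L^2}\ge3^{-k/2}\|c\|_2$. The first two facts give $\|F\|_{L^1}=2\,\E\max(F,0)\le2V$. By H\"older's inequality, $\|F\|_{L^2}\le\|F\|_{L^1}^{1/3}\|F\|_{L^4}^{2/3}$. Theorem~\ref{thm:hyper} then gives $\|F\|_{L^2}\le3^k\|F\|_{L^1}$.
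\end{proof}

\begin{lemma}\label{lem:overlap}
Let $x$ be a bounded random vector in $\R^{3n}$ and let $\tilde x$ be an independent copy of $x$. Then
\[
|\E f_j(x)|\le CV\bigl(\E\ip x{\tilde x}^j\bigr)^{1/2},\qquad 1\le j\le k .
\]
\end{lemma}

\begin{proof}
The numbers $\E\,x^J$ with $|J|=j$ are among the entries of the tensor $\E\,x^{\otimes j}$. The sum of the squares of all its entries is $\E\ip x{\tilde x}^j$. Now apply the Cauchy--Schwarz inequality and Lemma~\ref{lem:coeff}.
\end{proof}

\begin{remark}\label{rem:easy}
Since $|y|^2=9n$, Lemma~\ref{lem:overlap} gives
\begin{equation}\label{eq:levels}
|\E f_j(y)|\le Cn^{j/2}V .
\end{equation}
Together with Lemma~\ref{lem:shadow}, this yields $R_k(n)=O(n^{k/2})$.
\end{remark}

\section{Upper bounds for the approximation ratio}\label{sec:upper}
Throughout this section, $\rho$ is a state with $\tr(H\rho)=\lmax(H)$, and $y$ is the outcome of measuring it.

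\subsection{Even locality}
Both $y/3$ and $-y/3$ lie in $\B$. For even $k$, a positive combination of their energies reproduces the two top degrees exactly. The reflection $x\mapsto-x$ is the time reversal which is used for $k=2$ in~\cite{BGKT}.

\begin{theorem}\label{thm:even}
If $k$ is even, then $\lmax(H)\le Cn^{k/2-1}\lprod(H)$.
\end{theorem}

\begin{proof}
With $w_j=3^{k-1-j}(2+(-1)^j)$ we have
\[
3^kV\ge2\cdot3^{k-1}\,\E f(y/3)+3^{k-1}\,\E f(-y/3)=\sum_{j=1}^kw_j\,\E f_j(y).
\]
Since $k$ is even, $w_k=w_{k-1}=1$. Therefore
\[
\lmax(H)=\sum_{j=1}^k\E f_j(y)\le3^kV+\sum_{j=1}^{k-2}|1-w_j|\,|\E f_j(y)|,
\]
and the claim follows from~\eqref{eq:levels}.
\end{proof}

For odd $k$, matching the two top degrees in this way would require a negative weight. We therefore use a different point of $\B$.

\subsection{Description of the rounding}
Brand\~ao and Harrow~\cite{BH} obtain a product state by measuring some qubits and replacing the others by their conditional marginals. The measured qubits then lose their energy, which we cannot afford. We avoid this loss by letting two halves of the system predict each other. In statistics this device is called cross-fitting~\cite{DML}.

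\begin{definition}\label{def:rounding}
Let $\xi_1,\dots,\xi_n$ be independent Rademacher variables, independent of $y$, with color classes $S_\pm=\{i:\xi_i=\pm1\}$. Let $\F_+$ be the $\sigma$-algebra generated by $\xi$ and $(y_i)_{i\in S_-}$, and let $\F_-$ be generated by $\xi$ and $(y_i)_{i\in S_+}$. The \emph{residuals} and the \emph{rounded point} are
\[
d^\pm=y-\E[y\mid\F_\pm],\qquad s=y-d^+-d^-.
\]
\end{definition}

The residual $d^\pm$ vanishes outside $S_\pm$, and $s_i=\E[y_i\mid\F_\pm]$ for $i\in S_\pm$. Applying Lemma~\ref{lem:shadow} for each fixed $\xi$ shows that
\begin{equation}\label{eq:sizes}
s\in\B,\qquad |d_i^\pm|\le4\quad\text{for all }i.
\end{equation}
We compare the energies of $y$ and $s$ through the deterministic polynomial
\[
\varphi(a,b_+,b_-)=\E f(ay+b_+d^++b_-d^-)=\sum_{l+i+j\le k}\varphi_{lij}\,a^lb_+^ib_-^j .
\]
The next proposition says that only terms with at least two residual factors matter.

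\begin{proposition}\label{prop:second}
Let $\Lambda=\max\{|\varphi_{lij}|:i+j\ge2\}$. Then $\lmax(H)\le V+C\Lambda$.
\end{proposition}

\begin{proof}
Write $\varphi(1,b_+,b_-)=\sum_{i,j}\psi_{ij}b_+^ib_-^j$. Then $\psi_{00}=\E f(y)=\lmax(H)$, and $|\psi_{ij}|\le k\Lambda$ whenever $i+j\ge2$. The vector $y-d^+$ is $\F_+$-measurable and $\E[d^+\mid\F_+]=0$. Hence
\[
0=\E\ip{\nabla f(y-d^+)}{d^+}=\frac{\partial\varphi}{\partial b_+}(1,-1,0)=\psi_{10}+\sum_{i\ge2}i(-1)^{i-1}\psi_{i0}.
\]
Thus $|\psi_{10}|\le C\Lambda$, and in the same way $|\psi_{01}|\le C\Lambda$. Finally,~\eqref{eq:sizes} gives
\[
V\ge\E f(s)=\varphi(1,-1,-1)=\sum_{i,j}(-1)^{i+j}\psi_{ij}\ge\psi_{00}-C\Lambda.\qedhere
\]
\end{proof}

\subsection{Moments of the residuals}
A linear functional of $y$ with a unit coefficient vector can have size of order $\sqrt n$. For the residuals it has size $O(1)$, however entangled $\rho$ is. The reason is that the signs which define the coloring also act as independent random signs on the residuals. The proof uses the fact that a posterior sample can be exchanged with the true signal, known in spin glass theory as the Nishimori identity~\cite{Nishimori}.

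\begin{lemma}\label{lem:residual}
For every fixed $v\in\R^{3n}$ and $p\ge2$, we have $\|\ip v{d^\pm}\|_{L^p}\le6\sqrt p\,|v|$.
\end{lemma}

\begin{proof}
By the symmetry $\xi\mapsto-\xi$ it suffices to treat $d^+$. Let $y'$ be drawn from the conditional law of $y$ given $\F_+$, conditionally independently of $y$. Then $(\xi,y')$ has the same law as $(\xi,y)$. In particular, $y'$ is independent of $\xi$. Moreover, $d^+=\E[y-y'\mid\xi,y]$.

On $S_-$ we have $y_i=y_i'$, and on $S_+$ we have $\xi_i=1$. So $y_i-y_i'=\xi_i(y_i-y_i')$ for all $i$, and
\[
\ip v{y-y'}=\sum_{i=1}^n\xi_i\ip{v_i}{y_i}-\sum_{i=1}^n\xi_i\ip{v_i}{y_i'}.
\]
Conditionally on $y$, the first sum is a Rademacher sum of variance at most $9|v|^2$. By Theorem~\ref{thm:hyper}, its $L^p$ norm is at most $3\sqrt p\,|v|$. Conditioning on $y'$ gives the same bound for the second sum. The triangle inequality and the conditional Jensen inequality finish the proof.
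\end{proof}

For $k=3$ we need one more estimate. It bounds a quadratic symbol against matrices of bounded operator norm. The proof inverts an entrywise nonlinearity, as in Krivine's rounding~\cite{Krivine}.

\begin{lemma}\label{lem:quadratic}
Suppose that $f_2(x)\le V$ for all $x\in\B$. Then every symmetric $\Sigma\in\R^{3n\times3n}$ satisfies
\[
\Bigl|\sum_{J=\{\mu,\mu'\}}c_J\Sigma_{\mu\mu'}\Bigr|\le12e\,V\,\|\Sigma\|,
\]
where the sum is over all $J$ of size two.
\end{lemma}

\begin{proof}
By scaling, assume $\|\Sigma\|=1/4$. The off-diagonal part $\Sigma^\circ$ of $\Sigma$ then has norm at most $1/2$. Let $\Gamma$ be obtained by applying $\arsinh$ to each entry of $\Sigma^\circ$. The operator norm is submultiplicative for the entrywise product, and the Taylor coefficients of $\arsinh$ have the same moduli as those of $\arcsin$. Hence $\|\Gamma\|\le\arcsin(1/2)<1$.

Let $g$ be a centered Gaussian vector with covariance $I+\Gamma$, and define $x\in\B$ by the $3n$ coordinates $x_\mu=\sin(g_\mu)/\sqrt3$. For $\mu\ne\mu'$,
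\[
\E\,x_\mu x_{\mu'}=\frac{\E\cos(g_\mu-g_{\mu'})-\E\cos(g_\mu+g_{\mu'})}{6}=\frac{\sinh\Gamma_{\mu\mu'}}{3e}=\frac{\Sigma_{\mu\mu'}}{3e}.
\]
Since $\E f_2(x)\le V$, the sum in the statement is at most $3eV$. Replacing $\Sigma$ by $-\Sigma$ gives the other sign.
\end{proof}

\subsection{Odd locality}
We now estimate the coefficients of $\varphi$ from its values on a thin box. On this box, the one-sided bound $f\le V$ lets us control all of $f$ by its even part, which has degree at most $k-1$.

\begin{theorem}\label{thm:odd}
If $k=3$, then $\lmax(H)\le Cn^{1/2}\lprod(H)$. If $k\ge5$ is odd, then $\lmax(H)\le Cn^{k/2-3/4}\lprod(H)$.
\end{theorem}

\begin{proof}
Fix $\tau\in(0,1]$. For parameters in the box
\begin{equation}\label{eq:box}
|a|\le\tau/7,\qquad|b_+|\le1/7,\qquad|b_-|\le1/7,
\end{equation}
put $d=b_+d^++b_-d^-$ and $x=ay+d$. The two residuals have disjoint supports, so~\eqref{eq:sizes} gives $|x_i|\le3/7+4/7$. Thus $x$ and $-x$ lie in $\B$. By Lemma~\ref{lem:residual},
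\begin{equation}\label{eq:d}
\|\ip vd\|_{L^p}\le2\sqrt p\,|v|\qquad(v\in\R^{3n},\ p\ge2).
\end{equation}

Let $f_{\mathrm{ev}}=f_2+f_4+\dots+f_{k-1}$, and let $M$ be the maximum of $|\E f_{\mathrm{ev}}(x)|$ over the box. We have $f(x)\le V$, and also
\[
f(x)=2f_{\mathrm{ev}}(x)-f(-x)\ge2f_{\mathrm{ev}}(x)-V.
\]
Hence $|\varphi|\le V+2M$ on the box. All norms on the space of polynomials of degree at most $k$ in three variables are equivalent. Rescaling the box to $[-1,1]^3$ therefore gives $|\varphi_{lij}|\le C\tau^{-l}(V+M)$. If $i+j\ge2$, then $l\le k-2$. So Proposition~\ref{prop:second} yields
\begin{equation}\label{eq:master}
\lmax(H)\le C\tau^{-(k-2)}(V+M).
\end{equation}

\emph{The case $k\ge5$.} Take $\tau=n^{-1/4}$. Let $(\tilde y,\tilde d,\tilde x)$ be an independent copy of $(y,d,x)$. Then
\[
\ip x{\tilde x}=a^2\ip y{\tilde y}+\ip{ay}{\tilde d}+\ip{\tilde x}d .
\]
The first term has modulus at most $9n\tau^2/49\le\sqrt n$. The vectors $ay$ and $\tilde x$ have length at most $\sqrt n$, and they are independent of $\tilde d$ and of $d$, respectively. Applying~\eqref{eq:d} conditionally on them, we obtain
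\[
\|\ip x{\tilde x}\|_{L^j}\le(1+4\sqrt j)\sqrt n\qquad(j\ge2).
\]
Lemma~\ref{lem:overlap} now gives $|\E f_j(x)|\le Cn^{j/4}V$ for $2\le j\le k-1$. Hence $M\le Cn^{(k-1)/4}V$, and~\eqref{eq:master} becomes
\[
\lmax(H)\le Cn^{(k-2)/4}\,n^{(k-1)/4}\,V=Cn^{k/2-3/4}V.
\]

\emph{The case $k=3$.} Take $\tau=n^{-1/2}$, so that $|ay|\le3/7$. By~\eqref{eq:d}, $\|\ip vx\|_{L^2}\le4|v|$ for all $v$. Thus $\Sigma=\E\,xx^T$ has $\|\Sigma\|\le16$. Here $f_{\mathrm{ev}}=f_2$, and $f_2(z)=(f(z)+f(-z))/2\le V$ for all $z\in\B$. Lemma~\ref{lem:quadratic} gives $M\le CV$, and~\eqref{eq:master} gives $\lmax(H)\le Cn^{1/2}V$.
\end{proof}

\section{Matching lower bounds}\label{sec:lower}
The square of a sum of Pauli $Z$ operators is nonnegative and has a mean far below its maximum. This is the standard example of an asymmetric spectrum; see~\cite{HM}. We couple such a sum to an arbitrary two-local Hamiltonian, in a way that allows a large gain only above a chosen threshold.

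\subsection{Description of the construction}
Let $k\ge3$. Let $h$ be a traceless $2$-local Hamiltonian on $N$ qubits with $\|h\|\le1$, and let $\theta\in[0,1]$. For an integer $\ell\ge2$, put $r=\ell^4$. We take $r$ control qubits and $r$ further registers of $N$ qubits each, so that $n=r(N+1)$. Define
\[
U=\frac1r\sum_{i=1}^rZ_i,\qquad Q=\frac1r\sum_{j=1}^rh^{(j)},
\]
where $Z_i$ acts on the $i$th control qubit and $h^{(j)}$ is a copy of $h$ on the $j$th register. These operators act on disjoint sets of qubits and have spectra in $[-1,1]$. Clearly $\lmax(Q)=\lmax(h)$ and $\lprod(Q)=\lprod(h)$. We combine them through the polynomial
\[
P(u,q)=\begin{cases}
u^{k-2}(q-\theta),&k\text{ even},\\[2pt]
u(q-\theta)-\ell^2u^2(1-u)-\ell^{-2},&k=3,\\[2pt]
u^{k-2}(q-\theta u)-\ell u^{k-1}(1-u)-8\ell^{-3}u^{k-5}q^2,&k\ge5\text{ odd}.
\end{cases}
\]

\begin{lemma}\label{lem:P}
For $u,q\in[-1,1]$ the following hold.
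\begin{enumerate}
\item $P(u,q)$ is concave in $q$.
\item $P(1,q)\ge q-\theta-8\ell^{-2}$.
\item $P(u,q)\le0$ whenever $q\le\theta$.
\end{enumerate}
Moreover, $\beta:=-\ntr P(U,Q)$ satisfies $0\le\beta\le Cr^{-\alpha_k}$.
\end{lemma}

\begin{proof}
Statements (1) and (2) are immediate, because $k-5$ is even in the third case. So is (3) for even $k$.

Let $k=3$ and $q\le\theta$. If $u\ge0$, all three terms of $P$ are nonpositive. If $u<0$, then
\[
P(u,q)\le2|u|-\ell^2u^2-\ell^{-2}=-(\ell|u|-\ell^{-1})^2\le0 .
\]

Let $k\ge5$ be odd and $q\le\theta$. If $u\ge1/2$, then $q-\theta u\le1-u\le\ell u(1-u)$, so $P\le0$. If $u<1/2$, we drop the nonpositive term $-\theta u^{k-1}$ and get
\[
P(u,q)\le u^{k-5}\Bigl(|u|^3|q|-\frac\ell2u^4-\frac8{\ell^3}q^2\Bigr).
\]
If $|q|\le\ell|u|/2$, then $|u|^3|q|\le\ell u^4/2$. Otherwise $|u|<2|q|/\ell$, and $|u|^3|q|\le8q^4/\ell^3\le8q^2/\ell^3$. In both cases $P\le0$.

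It remains to compute $\beta$. The number $\ntr U^j$ is the $j$th moment of the mean of $r$ independent signs. It vanishes for odd $j$, and by Theorem~\ref{thm:hyper} it lies in $[0,Cr^{-j/2}]$ for even $j\le k$. Also $\ntr Q=0$ and $\ntr Q^2=r^{-1}\ntr h^2\le r^{-1}$. Hence
\[
\beta=\begin{cases}
\theta\,\ntr U^{k-2},&k\text{ even},\\[2pt]
2r^{-1/2},&k=3,\\[2pt]
(\theta+\ell)\,\ntr U^{k-1}+8\ell^{-3}\,\ntr U^{k-5}\,\ntr Q^2,&k\ge5\text{ odd}.
\end{cases}
\]
The first expression is $O(r^{1-k/2})$. The two terms of the last expression are $O(r^{1/4-(k-1)/2})$ and $O(r^{-3/4-(k-5)/2-1})$, and both exponents equal $3/4-k/2$.
\end{proof}

\begin{proposition}\label{prop:gadget}
The Hamiltonian $H=P(U,Q)+\beta I$ is traceless and $k$-local. Moreover:
\begin{enumerate}
\item $\lmax(H)\ge\lmax(h)-\theta-8\ell^{-2}$.
\item If $\lmax(h)\le\theta$, then $\lmax(H)\le\beta$.
\item If $\lprod(h)\le\theta$, then $\lprod(H)\le\beta$.
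\end{enumerate}
\end{proposition}

\begin{proof}
The operator $U^iQ^j$ is $(i+2j)$-local, so $H$ is $k$-local. It is traceless by the definition of $\beta$. Its eigenvalues are the numbers $P(u,q)+\beta$, where $u$ and $q$ are eigenvalues of $U$ and $Q$. Taking $u=1$ and $q=\lmax(h)$ proves (1), and Lemma~\ref{lem:P}(3) proves (2).

In a product state, the outcomes $u$ and $q$ of measuring $U$ and $Q$ are independent, and $\E q\le\lprod(h)\le\theta$. By Jensen's inequality in the variable $q$ and Lemma~\ref{lem:P}(3),
\[
\E P(u,q)\le\E P(u,\E q)\le0.
\]
This proves (3).
\end{proof}

\subsection{The optimal ratio}
We can now prove our first main result.

\begin{theorem}\label{thm:main}
For every fixed $k\ge2$ we have $R_k(n)=\Theta(n^{\alpha_k})$, with $\alpha_k$ as in~\eqref{eq:alpha}.
\end{theorem}

\begin{proof}
The upper bounds are Theorems~\ref{thm:even} and~\ref{thm:odd}. Since $R_k(n)\ge1$, the lower bound only needs a proof for $k\ge3$ and large $n$. Let
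\[
h=-\tfrac13(X\otimes X+Y\otimes Y+Z\otimes Z).
\]
Its eigenvalues are $1$ and $-1/3$. Its symbol is $-\ip{x_1}{x_2}/3$, so $\lprod(h)=1/3$. Apply Proposition~\ref{prop:gadget} with $\theta=1/3$ and $\ell=\lfloor(n/3)^{1/4}\rfloor\ge4$, and add idle qubits to reach $n$. Then
\[
\lmax(H)\ge\tfrac23-\tfrac12=\tfrac16,\qquad\lprod(H)\le\beta\le Cn^{-\alpha_k}.\qedhere
\]
\end{proof}

\begin{remark}
For $k=3$ the example is
\[
H=U\bigl(Q-\tfrac13I\bigr)-\sqrt r\,U^2(I-U)+r^{-1/2}I .
\]
It has $\lmax(H)\ge2/3$ and $\lprod(H)\le2r^{-1/2}$. Its smallest eigenvalue is of order $-\sqrt r$, and product states attain this order, in agreement with the norm bound of~\cite{BSVZ}. The example also shows that the inequality $\lmax(H)\le3^k\lprod(H)$ of~\cite[Proposition~E.1]{ACKK} does not extend from terms of weight exactly $k$ to terms of weight at most $k$.
\end{remark}

Theorem~\ref{thm:main} has a dual form which does not mention Hamiltonians.

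\begin{corollary}\label{cor:noise}
Let $\kappa_k(n)$ be the largest $\kappa\in[0,1]$ with the following property: for every $n$-qubit state $\rho$, there is a fully separable state with the same marginals on at most $k$ qubits as $\kappa\rho+(1-\kappa)2^{-n}I$. Then $\kappa_k(n)=1/R_k(n)=\Theta(n^{-\alpha_k})$.
\end{corollary}

\begin{proof}
The marginals of a state $\rho$ are encoded by the vector $(\tr\rho\sigma_J)_{1\le|J|\le k}$, and the noise multiplies this vector by $\kappa$. The vectors of fully separable states form a compact convex set whose support function at $c$ is $\lprod(H)$. By the separation theorem, the property holds if and only if $\kappa\tr(H\rho)\le\lprod(H)$ for all $\rho$ and all traceless $k$-local $H$.
\end{proof}

\section{Complexity of approximating the largest eigenvalue}\label{sec:complexity}
We now show that the loss in Theorem~\ref{thm:main} is not a weakness of product states in particular. As usual, approximation is formulated as a promise problem.

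\begin{definition}
An instance of $\mathrm{Gap}_k(\gamma)$ consists of a nonzero traceless $k$-local Hamiltonian $H$ on $n$ qubits, given by its $m$ nonzero rational Pauli coefficients, and a rational number $t>0$. The number $n$ is given in unary. It is a \emph{yes}-instance if $\lmax(H)\ge\gamma t$ and a \emph{no}-instance if $\lmax(H)\le t$. Here $\gamma\ge2$ is a function of $n$ or of $m$.
\end{definition}

\begin{theorem}[Kempe, Kitaev and Regev~\cite{KKR}]\label{thm:KKR}
For every fixed $k\ge2$ the following problem is $\QMA$-complete. We are given a $k$-local Hamiltonian on $N$ qubits, as a sum of $\poly(N)$ terms of norm at most $\poly(N)$ specified by $\poly(N)$ bits, and numbers $a<b$ with $b-a\ge1/\poly(N)$. We must decide whether its smallest eigenvalue is at most $a$ or greater than $b$.
\end{theorem}

Take $k=2$, subtract the normalized trace, change the sign and rescale. It follows that it is $\QMA$-hard to distinguish
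\begin{equation}\label{eq:source}
\lmax(h)\ge\theta+\delta\quad\text{(yes)}\qquad\text{from}\qquad\lmax(h)\le\theta\quad\text{(no)},
\end{equation}
where $h$ is traceless and $2$-local on $N$ qubits, $\|h\|\le1$, all data are rational, and $\delta\ge1/\poly(N)$. We may assume $\theta\in[0,1]$, since otherwise $0\le\lmax(h)\le1$ decides the instance.

\subsection{The threshold in the number of qubits}
Our second main result locates the transition from $\NP$ to $\QMA$.

\begin{theorem}\label{thm:complexity}
Let $k\ge3$.
\begin{enumerate}
\item There is a constant $K$, depending only on $k$, such that $\mathrm{Gap}_k(Kn^{\alpha_k})$ is in $\NP$.
\item For every fixed $\varepsilon\in(0,\alpha_k)$, the problem $\mathrm{Gap}_k(\max\{2,n^{\alpha_k-\varepsilon}\})$ is $\QMA$-complete.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) By Theorem~\ref{thm:main}, we can choose $K$ so that every yes-instance has a point $x\in\B$ with $f(x)\ge2t$. Truncating each coordinate of $x$ toward zero after $L$ binary digits keeps $x$ in $\B$ and changes $f(x)$ by at most $k\|c\|_12^{-L}$. So there is a rational $x\in\B$ of polynomial size with $f(x)>t$. This can be checked in polynomial time, and no such $x$ exists in a no-instance.

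(2) We first show membership in $\QMA$. With $C_0=2\cdot3^{2k}$, Lemma~\ref{lem:coeff} gives
\[
\lmax(H)\ge\|c\|_2/C_0\ge\|c\|_1/(C_0m).
\]
If $t<\|c\|_1/(C_0m)$, the instance cannot be a no-instance, and we accept. Otherwise the two thresholds differ by at least $t\ge\|c\|_1/(C_0m)$. Then $-H/\|c\|_1$ gives an instance of the problem in Theorem~\ref{thm:KKR}.

For hardness, take an instance of~\eqref{eq:source}. Let $C_1$ be an integer constant with $\beta\le C_1r^{-\alpha_k}$ in Lemma~\ref{lem:P}. Choose an integer $\ell\ge2$ of size $\poly(N)$ such that, with $r=\ell^4$,
\[
8\ell^{-2}\le\delta/2,\qquad r^{\varepsilon}\ge4C_1(N+1)^{\alpha_k}/\delta .
\]
Let $H$ be the Hamiltonian of Proposition~\ref{prop:gadget} and put $t=C_1r^{-\alpha_k}$. The number $t$ is rational because $4\alpha_k$ is an integer. The Pauli expansion of $H$ is rational and can be computed in polynomial time. (If $H=0$, then~\eqref{eq:source} is a no-instance by Proposition~\ref{prop:gadget}(1), and we output a fixed no-instance.)

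In the no case, $\lmax(H)\le\beta\le t$. In the yes case, since $n=r(N+1)$,
\[
\lmax(H)\ge\delta/2\ge2C_1(N+1)^{\alpha_k}r^{-\varepsilon}\ge2n^{\alpha_k-\varepsilon}t\ge\max\{2,n^{\alpha_k-\varepsilon}\}\,t.\qedhere
\]
\end{proof}

Call a family of states \emph{classically tractable} if its $n$-qubit members have descriptions of size $\poly(n)$, whose validity can be checked in polynomial time, and from which each $k$-body Pauli expectation can be computed to $L$ bits in time $\poly(n,L)$. Stabilizer states, matrix product states of polynomial bond dimension and outputs of constant-depth circuits, with suitably discretized parameters, are examples.

\begin{corollary}\label{cor:ansatz}
Let $k\ge3$ and $\varepsilon\in(0,\alpha_k)$. Suppose that a classically tractable family contains, for all large $n$ and every traceless $k$-local $H$ on $n$ qubits, a state of energy at least $\lmax(H)/n^{\alpha_k-\varepsilon}$. Then $\NP=\QMA$ as classes of promise problems.
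\end{corollary}

\begin{proof}
Consider the $\QMA$-complete problem of Theorem~\ref{thm:complexity}(2) with $\varepsilon/2$ in place of $\varepsilon$. Instances with bounded $n$ can be solved directly. For large $n$, a yes-instance has a member of the family with energy at least $n^{\varepsilon/2}t\ge2t$. In a no-instance, every state has energy at most $t$. So the description of the state is an $\NP$ witness.
\end{proof}

\subsection{The threshold in the number of terms}
If the approximation factor is measured by the number $m$ of Pauli terms, then for $k\ge4$ the problem passes directly from polynomial time to $\QMA$-hardness.

\begin{theorem}\label{thm:terms}
Let $k\ge4$. There is a constant $K$, depending only on $k$, such that $\mathrm{Gap}_k(K\sqrt m)$ can be solved in deterministic polynomial time. For every fixed $\varepsilon\in(0,1/2)$, the problem $\mathrm{Gap}_k(\max\{2,m^{1/2-\varepsilon}\})$ is $\QMA$-complete.
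\end{theorem}

\begin{proof}
With $C_0$ as above, $\|c\|_2/C_0\le\lmax(H)\le\|c\|_1\le\sqrt m\,\|c\|_2$. For $K=2C_0$ it therefore suffices to test whether $\|c\|_2^2>C_0^2t^2$.

Membership in $\QMA$ was shown in the proof of Theorem~\ref{thm:complexity}. For hardness, take an instance of~\eqref{eq:source}, which we may assume has $h\ne0$. Choose an integer $r\ge(6N/\delta)^{1/(2\varepsilon)}$ of size $\poly(N)$. With $U$ on $r$ control qubits and a single copy of $h$, put
\[
H=U^2\otimes(h-\theta I)+\frac\theta rI,\qquad t=\frac1r .
\]
This Hamiltonian is nonzero, traceless and $4$-local, and it has $m\le9N^2r^2$ terms. In the no case, $\lmax(H)\le\theta/r\le t$. In the yes case,
\[
\lmax(H)\ge\delta\ge6Nr^{-2\varepsilon}\ge2(3Nr)^{1-2\varepsilon}t\ge2m^{1/2-\varepsilon}t.\qedhere
\]
\end{proof}

\begin{remark}
These results do not prove the quantum PCP conjecture~\cite{AAV}. That conjecture asks for hardness with a gap which is a constant fraction of the total interaction strength. In our instances the ratio of the two thresholds is large, but their difference is only an inverse polynomial fraction of $\|c\|_1$. Tracelessness is what makes the ratio meaningful, since it rules out a shift of the spectrum by a multiple of the identity.
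\end{remark}

\section{Conclusions \& Outlook}\label{sec:conclusions}
We determined the worst-case product-state approximation ratio for traceless $k$-local qubit Hamiltonians up to a factor depending only on $k$. The ratio is bounded for $k=2$ and grows polynomially for every $k\ge3$, with the exponent given in~\eqref{eq:alpha}. The same exponent separates approximation factors in $\NP$ from $\QMA$-complete ones.

Our upper bounds show that a good product state exists, but they do not find one in classical polynomial time. We have also not optimized the dependence of the constants on $k$. A natural next question is the optimal ratio as a function of the number of terms per qubit. By~\cite{HM}, this ratio is bounded when that number is bounded, and $\lmax(H)$ is then a constant fraction of $\|c\|_1$. Proving $\QMA$-hardness of any constant factor larger than one in that regime would establish the quantum PCP conjecture.

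\end{document}
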